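\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[hmargin=2.8cm,vmargin=2.8cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}

\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\renewcommand\P{\mathbb{P}}
\renewcommand\O{\mathscr{O}}
\newcommand\sym{\mathsf{S}}
\newcommand\rk{\operatorname{rk}}
\newcommand\vol{\operatorname{vol}}
\newcommand\SU{\operatorname{SU}}
\newcommand\ddb{i\partial\bar\partial}

\begin{document}
\title{Symmetric tensors and foliations with trivial canonical class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for a non-uniruled projective manifold $X$, the algebra $H^0(X,\sym^{\bullet}T_X)$ is the ring of invariants of a compact linear group. This determines its Krull dimension and sharpens the bound of Beauville and Liu. We also prove, in every dimension, their conjecture on pseudo-effective tangent bundles. Both results come from a decomposition theorem for regular foliations with $c_1=0$ on compact K\"ahler manifolds, which contains a conjecture of Pereira and Touzet.
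\end{abstract}
\maketitle

\section{Introduction}
On a complex projective manifold $X$ of dimension $n$, the symmetric contravariant tensors form a graded algebra
\[S(X):=\bigoplus_{k\geq 0}H^0(X,\sym^kT_X)\,.\]
Beauville and Liu \cite{BL} proved that $\dim S(X)\leq n-\kappa(X)$, and found the case of equality. They conjectured that, for $X$ not uniruled, $T_X$ is pseudo-effective exactly when it acquires a nonzero unitary flat subbundle on a finite \'etale covering. They obtained this for $n\leq 5$, by reducing it to a conjecture of Pereira and Touzet on foliations \cite[\S 6.5]{PT}.

In this note we determine $S(X)$ for every non-uniruled $X$. The bundle $T_X$ has a largest unitary flat subbundle $U$. If $V$ is its fiber and $K$ the closure of its monodromy group, then
\[S(X)\cong(\sym^{\bullet}V)^K\,.\]
Thus $S(X)$ is finitely generated, and we get an exact formula for its dimension. It implies a stronger form of the bound of \cite{BL}, with $\kappa(X)$ replaced by the numerical dimension and with two correction terms (Theorem \ref{main}, \S 5). Moreover $T_X$ is pseudo-effective if and only if $U\neq 0$, which proves the conjecture of Beauville and Liu (Theorem \ref{psef}, \S 6). The examples of \S 2 show that $K$ may be infinite, and that finite generation can fail for uniruled varieties.

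The main step is an analogue for foliations of the Beauville--Bogomolov decomposition (Theorem \ref{dec}). We prove it in \S 3 when $K_X$ is pseudo-effective. This already gives the Pereira--Touzet conjecture, and it is all that is used in \S 5 and \S 6. In \S 4 we extend it to all compact K\"ahler manifolds; for non-projective ones this extension relies on Ou's recent characterization of uniruledness \cite{Ou}.

\smallskip
\noindent\textbf{Notations}: Manifolds are connected, and Chern classes are taken in real cohomology. A \emph{foliation} is an integrable holomorphic subbundle of $T_X$, so it is always regular. If $T_X=F\oplus G$ for two foliations $F,G$, every point has a \emph{product chart}: a product of polydiscs $D\times W$, with coordinates $(z,w)$, in which $F=T_D$ and $G=T_W$. A bundle is \emph{unitary flat} if it comes from a unitary representation of $\pi_1(X)$, irreducible or not. On a compact manifold its holomorphic sections are parallel, and consequently its holomorphic direct summands are unitary flat.

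\section{Two examples}
\subsection{Families of abelian varieties}\label{shim}
Flat foliations with infinite monodromy appear in \cite[\S 4]{PT}, following Faltings. We use a variant based on Shimura's families over ball quotients.

Let $N\geq 2$, and endow $\Lambda=\Z[e^{i\pi/4}]^N$ with the Hermitian form $|x_1|^2+\ldots+|x_{N-1}|^2-\sqrt2\,|x_N|^2$. The two complex embeddings fixing $i$ identify $\Lambda\otimes\mathbb{R}$ with a sum $W_1\oplus W_2$ of Hermitian spaces of signatures $(N-1,1)$ and $(N,0)$. A torsion free subgroup $\Gamma$ of finite index in $\SU(\Lambda)$ is dense in $\SU(W_2)$. It acts freely on the ball of negative lines $\ell\subset W_1$, with compact quotient $B$. Reversing the complex structure on $\ell$, and keeping it on $\ell^{\perp}\oplus W_2$, turns $(\Lambda\otimes\mathbb{R})/\Lambda$ into a polarized abelian variety. This defines an abelian scheme over $B$; let $g:X\to B$ be its $m$-th fiber power, $m\geq1$. The projective manifold $X$ contains no rational curve.

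\begin{prop}
We have $S(X')\cong\sym^{\bullet}(W_2^{\oplus m})^{\SU(W_2)}$ for every finite \'etale covering $X'$ of $X$. This algebra is $\C$ if $m<N$; otherwise it is the homogeneous coordinate ring of the Grassmannian $\mathbb{G}(N,m)$, generated in degree $N$.
\end{prop}
\begin{proof}
On $B$ we have the tautological line bundle $\ell$, the quotient $Q=W_1/\ell$, and the flat bundle $E$ defined by $W_2$. The bundle $T_B=\ell^{-1}\otimes Q$ is K\"ahler--Einstein, and $K_B=\ell^N$ is ample. Hence $T_B$, $Q$ and $\ell^{-1}$ are semi-stable of negative slope with respect to $K_B$. Since $T_{X/B}=g^*(E\oplus Q\oplus\ell^{-1})^{\oplus m}$, the quotient of $\sym^kT_X$ by $g^*\sym^k(E^{\oplus m})$ is filtered by pull-backs of semi-stable bundles of negative slope, which have no nonzero section. Therefore $H^0(X,\sym^kT_X)=\sym^k(W_2^{\oplus m})^{\Gamma}$. The same argument applies to $X'$, using the Stein factorization of $X'\to B$. The last assertion is the first fundamental theorem of invariant theory.
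\end{proof}
In particular $S(X)$ can be large although no finite \'etale covering of $X$ has an abelian factor.

\subsection{A uniruled threefold}
Let $B$ be an elliptic curve, $L_1$ a line bundle of degree $1$ on $B$, and $L_2$ a non-torsion line bundle of degree $0$.
\begin{prop}
For $X=\P_B(\O_B\oplus L_1\oplus L_2)$, the algebra $S(X)$ is not finitely generated.
\end{prop}
\begin{proof}
The torus $(\C^*)^2$ acts on $X$, which contains as an open subset a principal bundle $g:P\to B$. We index the weights so that $L_1^a\otimes L_2^b$ is the part of weight $(a,b)$ of $g_*\O_P$. The weights occurring in the domain $S(X)$ form a monoid $\Sigma\subset\Z^2$, which would be finitely generated if $S(X)$ were.

We have $T_P=g^*E$ equivariantly, with $E$ an extension of $\O_B$ by $\O_B^2$. So if $(a,b)\in\Sigma$, then $H^0(B,\sym^kE\otimes L_1^a\otimes L_2^b)\neq0$ for some $k$; this forces $a>0$ or $a=b=0$. On the other hand every weight occurs in $S(\P^2)$, as one sees by multiplying root vector fields. An element of $S(\P^2)$ of weight $(1,b)$ and a nonzero section of $L_1\otimes L_2^b$ define a vertical tensor on $X$ of weight $(1,b)$. Thus $\Sigma$ contains the infinitely many indecomposable elements $(1,b)$.
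\end{proof}

\section{Foliations with $c_1=0$}
\begin{thm}\label{dec}
Let $X$ be a compact K\"ahler manifold, and $F$ a foliation on $X$ with $c_1(F)=0$. There exist a decomposition $F=U\oplus C$ and a finite \'etale covering $Z\times Y\to X$ such that $U$ is unitary flat, $Z$ is simply connected with $c_1(Z)=0$, and $C$ pulls back to $p_Z^*T_Z$.
\end{thm}
If $F$ is stable, one of the two summands is zero. Since $c_2(U)=0$, we get:
\begin{cor}
If moreover $F$ is stable and $c_2(F)\neq0$, all the leaves of $F$ are compact.
\end{cor}
For $X$ projective and not uniruled, this is the Pereira--Touzet conjecture (Conjecture 2 of \cite{BL}). It was known in codimension $1$ \cite{To} and in rank $\leq3$ \cite{Dr}. Foliations of rank $2$ on arbitrary projective manifolds are treated in \cite{DPPT}, and flat foliations in \cite{PT} and \cite{DPPT}. The preprint \cite{OA} splits the universal cover of any compact K\"ahler manifold with two complementary foliations; we will not use it.

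\subsection{Transverse Ricci-flat metrics}
By a \emph{transverse Ricci-flat metric} for $F$ we mean a smooth, closed, semi-positive $(1,1)$-form $\eta$, whose kernel is a foliation $G$ complementary to $F$, and which induces a Ricci-flat metric on each leaf of $F$. In a product chart, $\eta$ is the pull-back of a Ricci-flat K\"ahler metric on $D$. Given such a form, one can follow the proof of the classical decomposition theorem \cite{CG}, \cite{B}.

\begin{lem}\label{cg}
Theorem \emph{\ref{dec}} holds for $F$ if its pull-back to some finite \'etale covering $X_1$ of $X$ has a transverse Ricci-flat metric $\eta$.
\end{lem}
\begin{proof}
Endow $X_1$ with the orthogonal sum of $\eta$ and any metric on $G$. The leaves of $F$ are totally geodesic, and their orthogonal distribution is integrable. By \cite[Theorem A]{BH}, the universal cover is then a product $L\times M$, with $F$ and $G$ tangent to the two factors. The product charts show that this splitting is holomorphic. The form $\eta$ comes from a Ricci-flat K\"ahler metric on $L$, which is complete because $X_1$ is compact. The group $\pi_1(X_1)$ acts diagonally; it acts on $L$ by holomorphic isometries, and some compact subset of $L$ meets every orbit.

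By de Rham's theorem $L=\C^r\times Z$, where $Z$ has no flat factor, and isometries respect this product. By the splitting theorem \cite{CG}, $Z$ contains no geodesic line. It follows that $Z$ is compact. Otherwise it would contain arbitrarily long minimizing segments, and moving their midpoints into a fixed compact set by isometries would give a line in the limit. Killing fields on $Z$ are parallel by Bochner's theorem, hence zero, so the isometry group of $Z$ is finite.

Choose $\Gamma\subset\pi_1(X_1)$ of finite index, normal in $\pi_1(X)$, and acting trivially on $Z$. The corresponding Galois covering of $X$ is $Z\times Y$, with $Y=(\C^r\times M)/\Gamma$. On it $F$ becomes $U'\oplus p_Z^*T_Z$, with $U'$ unitary flat.

A unitary flat bundle on $Z\times Y$ is trivial on each $Z\times\{y\}$, and $H^0(Z,T_Z)=H^0(Z,\Omega^1_Z)=0$. So there is no nonzero homomorphism, in either direction, between such a bundle and $p_Z^*T_Z$. Hence the Galois group preserves both summands, and they descend to a decomposition $F=U\oplus C$ on $X$. Finally $U$ is a direct summand of the direct image of $U'$, so it is unitary flat.
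\end{proof}

\subsection{A Monge--Amp\`ere equation}
Let $R$ be a compact K\"ahler manifold of dimension $m$. A \emph{psh volume form} on $R$ is a form locally equal to $e^{\phi}\,i^{m^2}dx\wedge d\bar x$, where $dx=dx_1\wedge\ldots\wedge dx_m$ and $\phi\not\equiv-\infty$ is plurisubharmonic (psh). Such a form exists if and only if $K_R$ is pseudo-effective. The next lemma is due to Demailly, and is the main step of \cite{De2}.

\begin{lem}\label{dem}
Let $N$ be a line bundle on $R$, with a singular metric such that $|s|^2=e^{-\phi}$ with $\phi$ psh for each local generator $s$. Let $N\to\Omega^k_R$ be a homomorphism, and $\theta$ the image of $s$. Then $\partial(e^{\phi}\theta)=0$ as a current.
\end{lem}
\begin{proof}
We recall the argument. We may assume $k<m$. Fix a K\"ahler form $\omega$. By \cite{De1} there are smooth metrics on $N$ whose weights $\phi_j$ decrease to $\phi$ and satisfy $\ddb\phi_j\geq-\lambda_j\omega$, where the functions $\lambda_j\geq0$ are uniformly bounded and tend to $0$ almost everywhere. Put $\partial(e^{\phi_j}\theta)=e^{\phi_j}\theta_j$. We have an equality of global forms
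\[\ddb\bigl(e^{\phi_j}i^{k^2}\theta\wedge\bar\theta\bigr)=e^{\phi_j}\bigl(i^{(k+1)^2}\theta_j\wedge\bar\theta_j+\ddb\phi_j\wedge i^{k^2}\theta\wedge\bar\theta\bigr)\,.\]
Integrating against $\omega^{m-k-1}$ gives $\int e^{\phi_j}|\theta_j|^2\omega^m\to0$, hence $\partial(e^{\phi_j}\theta)\to0$ in $L^2_{\rm loc}$.
\end{proof}

A semi-positive $(1,1)$-form $\sigma$ induces a Hermitian form on $p$-vectors. For a $p$-vector $v$ we write $v^{\sigma}$ for the $(p,0)$-form $\langle\,\cdot\,,v\rangle_{\sigma}$. Its conjugate is a constant multiple of the contraction $\iota_v\sigma^p$.

The following proposition is the heart of the proof. In this section it will be applied with $\omega$ K\"ahler and $R^{\circ}=R$; the general case is needed in \S 4.

\begin{prop}\label{key}
Let $\omega$ be a smooth, closed, semi-positive $(1,1)$-form on $R$, and $\Theta$ a psh volume form with $\int\Theta=\int\omega^m>0$. Let $R^{\circ}$ be an open set of full measure contained in the ample locus of $[\omega]$. Let $F$ be a foliation of rank $p\geq1$ on $R^{\circ}$, and $v$ a nowhere vanishing holomorphic section of $\det F\subset\bigwedge^pT_{R^{\circ}}$. Assume:

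\emph{a)} $v^{\omega}$ extends to a smooth form on $R$;

\emph{b)} $\iota_v\Theta$ and $\iota_{\bar v}\iota_v\Theta$ are integrable, and closed as currents on $R$;

\emph{c)} the function $\alpha(v)$ is constant for every $\alpha\in H^0(R,\Omega^p_R)$.

\noindent Then $F$ has a transverse Ricci-flat metric on $R^{\circ}$. Its kernel is that of a pointwise decomposable form $\alpha\in H^0(R,\Omega_R^p)$ with $\alpha(v)\neq0$.
\end{prop}
\begin{proof}
We normalize so that $\int\Theta=\int\omega^m=1$. Since $\Theta$ has bounded density, there is a bounded $\omega$-psh function $\varphi$ such that $\sigma:=\omega+\ddb\varphi$ satisfies $\sigma^m=\Theta$ \cite[Theorems A and B]{BEGZ}. Since the logarithm of this density is quasi-psh, $\Delta\varphi$ is locally bounded on the ample locus; this is the form of Yau's estimate given in \cite{Pa} and \cite[Appendix B]{BBEGZ}. So on $R^{\circ}$ the form $\sigma$ has locally bounded coefficients, and is positive definite almost everywhere.

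Let $\Xi$ be a closed positive current of bidimension $(k,k)$ on $R$, with locally bounded coefficients on $R^{\circ}$. The Bedford--Taylor product $\sigma^k\wedge\Xi$ is a positive measure with the same mass as $\omega^k\wedge\Xi$. On $R^{\circ}$ it is the pointwise product, as one sees by regularizing local potentials by convolution. Thus
\begin{equation}\label{mass}
\int_{R^{\circ}}\sigma^k\wedge\Xi\leq\int_R\omega^k\wedge\Xi\,.
\end{equation}

As $v$ is holomorphic and $\omega$ is closed, $\partial v^{\omega}=0$. By a) and Hodge theory we can write
\[v^{\omega}=\alpha+\partial\xi\,,\]
with $\alpha$ holomorphic and $\xi$ smooth on $R$. Let $a$ be the constant $\alpha(v)$. We claim that $v^{\sigma}=\alpha$.

A constant multiple $\Xi$ of $\iota_{\bar v}\iota_v\Theta$ satisfies $\gamma^p\wedge\Xi=|v|^2_{\gamma}\,\Theta$ for every semi-positive $(1,1)$-form $\gamma$. It is positive, and closed by b). We also have $(\partial\xi)(v)\,\Theta=\pm\,d\xi\wedge\iota_v\Theta$, whose integral is zero by b). So (\ref{mass}) gives
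\begin{equation}\label{one}
\int|v|^2_{\sigma}\,\Theta\leq\int|v|_{\omega}^2\,\Theta=\int v^{\omega}(v)\,\Theta=a\,.
\end{equation}
In particular $a$ is real and positive.

Let $c$ be the constant such that $c\,\beta\wedge\bar\beta'\wedge\gamma^{m-p}=\langle\beta,\beta'\rangle_{\gamma}\,\gamma^m$ for all $(p,0)$-forms $\beta,\beta'$ and all $\gamma>0$. Then $c\,\beta\wedge\overline{v^{\gamma}}\wedge\gamma^{m-p}=\beta(v)\,\gamma^m$, and by continuity this also holds for $\gamma\geq0$. Applying (\ref{mass}) to $c\,\alpha\wedge\bar\alpha$, and then Stokes' formula, we get
\begin{equation}\label{two}
\int|\alpha|^2_{\sigma}\,\Theta\leq c\int\alpha\wedge\bar\alpha\wedge\omega^{m-p}=c\int\alpha\wedge\overline{v^{\omega}}\wedge\omega^{m-p}=a\,.
\end{equation}
Now $|v^{\sigma}-\alpha|^2_{\sigma}=|v|^2_{\sigma}-2a+|\alpha|^2_{\sigma}$. By (\ref{one}) and (\ref{two}) its integral against $\Theta$ is $\leq0$. Therefore, almost everywhere,
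\[v^{\sigma}=\alpha\qquad\mbox{and}\qquad|v|_{\sigma}^2=a\,.\]

It follows that $\alpha$ is decomposable almost everywhere, hence everywhere. It is closed and $\alpha(v)\neq0$, so its kernel is a foliation $G$ on $R^{\circ}$ complementary to $F$. The equality $v^{\sigma}=\alpha$ says that $F$ and $G$ are $\sigma$-orthogonal. Thus $\sigma=\eta+\zeta$, where in a product chart
\[\eta=i\sum g_{j\bar k}\,dz_j\wedge d\bar z_k\,,\qquad\zeta=i\sum h_{j\bar k}\,dw_j\wedge d\bar w_k\,.\]
Each term of $d\eta$ contains at least two of the differentials $dz_j,d\bar z_k$, and each term of $d\zeta$ at most one. Hence the currents $\eta$ and $\zeta$ are both closed, and the $g_{j\bar k}$ do not depend on $w$. So $\eta=\ddb u$ for a psh function $u$ on $D$ with locally bounded Laplacian.

Since $\alpha$ is closed, it equals $f(z)\,dz_1\wedge\ldots\wedge dz_p$, with $f$ holomorphic and nowhere zero. The equality $|v|^2_{\sigma}=a$ becomes
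\[\det(u_{j\bar k})=|f|^2/a\,.\]
For $p=1$ this shows that $\eta$ is smooth. For $p\geq2$, a psh solution of such an equation with smooth positive right hand side is smooth as soon as it lies in $W^{2,s}_{\rm loc}$ for some $s>p(p-1)$ \cite{BD}; our $u$ does so for every finite $s$. Thus $\eta$ is smooth, and the equation says that it is Ricci-flat on $D$.
\end{proof}

\subsection{Proof of Theorem \ref{dec} when $K_X$ is pseudo-effective}\label{pseff}
We may assume $p:=\rk F\geq1$. The line bundle $\det F$ is torsion: see \cite{LPT} or \cite[Proposition 2.6]{PT} in the projective case, and \cite[\S 3]{DPPT} in general. On a finite \'etale covering, which we still call $X$, it has a nowhere vanishing section $v$. Let $\omega$ be a K\"ahler form, and $\Theta$ a psh volume form with the same total mass as the top power of $\omega$. We apply Proposition \ref{key} with $R=R^{\circ}=X$.

Conditions a) and c) are clear. With $\theta=\iota_v\,dx$, the forms in b) are locally constant multiples of $e^{\phi}\theta\wedge d\bar x$ and $e^{\phi}\theta\wedge\bar\theta$. They are bounded, and $\partial$-closed by Lemma \ref{dem} applied to $N=K_X$. The first is $\bar\partial$-closed for degree reasons, and the second because it is real up to a constant factor. So $F$ has a transverse Ricci-flat metric, and Lemma \ref{cg} applies.\qed

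\section{The uniruled case}
Now $X$ is any compact K\"ahler manifold, of dimension $n$, and $F$ is a foliation of rank $p\geq1$ with $c_1(F)=0$. We first construct a complement to $F$; then we apply Proposition \ref{key} on the rational quotient of $X$.

\subsection{A complementary foliation}
\begin{prop}\label{ck}
For every K\"ahler form $\omega$ on $X$, the image of $[\omega^p]$ under $H^p(X,\Omega_X^p)\to H^p(X,\det F^*)$ is nonzero. Consequently $\det F$ is torsion, and $T_X=F\oplus G$ for some foliation $G$.
\end{prop}
The first assertion is conjectured for all foliations in \cite[\S 3]{DPPT}, where it is shown to imply the second one when $c_1(F)=0$. Our use of Bishop's inequality is inspired by \cite{DPS}.
\begin{proof}
Suppose that the image is zero, and let $L$ be a leaf of $F$. Restricting a Dolbeault primitive to $L$, we find a bounded $(p,p-1)$-form $\xi$ on $L$ with $d\xi=\omega^p$.

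The curvature of the metric induced by $\omega$ on $\det F$ is $\ddb f$ for some smooth function $f$ on $X$; on $L$ this is the Ricci form. Since $X$ is compact, $(L,\omega)$ is complete with bounded geometry, and $f$ has bounded derivatives of all orders on $L$. Under these hypotheses \cite[Theorem 4.4]{CY} provides, for each $\varepsilon>0$, a smooth function $\varphi$ on $L$, bounded together with its derivatives, such that $\omega+\ddb\varphi$ is uniformly equivalent to $\omega$ and
\[(\omega+\ddb\varphi)^p=e^{\varepsilon\varphi+f}\omega^p\,.\]
These bounds may depend on $\varepsilon$. Put $u=\varepsilon\varphi$ and $\sigma=\varepsilon\omega+\ddb u$. The Omori--Yau maximum principle gives $|u|\leq\sup|f|$. The metric $\sigma$ is complete, and
\[\operatorname{Ric}(\sigma)=-\ddb u=\varepsilon\omega-\sigma\geq-\sigma\,.\]
Let $\rho$ be the $\sigma$-distance to a point of $L$. By Bishop's inequality there is $b>0$, depending only on $p$, such that the Lipschitz function $\chi=e^{-b\rho}$ is square integrable. It satisfies $i\partial\chi\wedge\bar\partial\chi\leq A\chi^2\sigma$ almost everywhere, where $A>0$ depends only on $p$.

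All the integrals below converge absolutely and $L$ is complete, so we may integrate by parts. We get
\begin{align*}
\int_L\chi^2e^{2Au}(\sigma-\varepsilon\omega)\wedge\omega^{p-1}
&=-\int_Le^{2Au}\bigl(2A\chi^2\,i\partial u\wedge\bar\partial u+2\chi\operatorname{Re}(i\partial\chi\wedge\bar\partial u)\bigr)\wedge\omega^{p-1}\\
&\leq\frac1{2A}\int_Le^{2Au}\,i\partial\chi\wedge\bar\partial\chi\wedge\omega^{p-1}\\
&\leq\frac12\int_L\chi^2e^{2Au}\,\sigma\wedge\omega^{p-1}\,.
\end{align*}
Hence $\int\chi^2e^{2Au}\sigma\wedge\omega^{p-1}\leq2\varepsilon\int\chi^2e^{2Au}\omega^p$, and
\[\int_Li\partial\chi\wedge\bar\partial\chi\wedge\omega^{p-1}\leq A\int_L\chi^2\sigma\wedge\omega^{p-1}\leq2A\,e^{4A\sup|f|}\,\varepsilon\int_L\chi^2\omega^p\,.\]
By the Cauchy--Schwarz inequality,
\[\int_L\chi^2\omega^p=-2\int_L\chi\,d\chi\wedge\xi\leq c\sqrt{\varepsilon}\int_L\chi^2\omega^p\,,\]
with $c$ independent of $\varepsilon$. This is absurd for $\varepsilon$ small.
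\end{proof}
By Lemma \ref{cg} we may pass to a finite \'etale covering and look for a transverse Ricci-flat metric there. So we assume from now on that $\det F$ has a nowhere vanishing section $v$. Then $G$ is the kernel of a holomorphic $p$-form $\alpha_0$. We fix a K\"ahler form $\omega_X$ on $X$.

\subsection{The rational quotient}
The rational quotient of $X$ is an almost holomorphic fibration with rationally connected general fibers, whose base is not uniruled \cite{Ca}, \cite{GHS}. Let $m$ be the dimension of the base, and $\mathscr{P}\subset T_X$ the saturated subsheaf tangent to the fibration. We call \emph{fiber} any compact, rationally connected leaf of $\mathscr{P}$ in the open set where $\mathscr{P}$ is a subbundle. Fibers are simply connected. By Reeb stability their union $X^{\circ}$ is open, and they are the fibers of a proper submersion $\pi:X^{\circ}\to R^{\circ}$. In particular they all have the same volume.

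Let $R_0$ be the normalization of the component of the cycle space of $X$ containing the fibers. It is a compact K\"ahler space \cite{Li}, \cite{Va}, projective if $X$ is. A cycle close to a fiber is a fiber, so $R^{\circ}$ is an open subset of the smooth locus of $R_0$. The sets $X^{\circ}$ and $R^{\circ}$ contain dense Zariski open subsets of $X$ and $R_0$.

The fibers carry no nonzero holomorphic form of positive degree, so on $X^{\circ}$ the form $\alpha_0$ is a pull-back from $R^{\circ}$. Hence $\mathscr{P}\subset G$, and over a small ball of $R^{\circ}$ the foliation $G$ is defined by a submersion $(t_1,\ldots,t_p)$. Let $(e_1,\ldots,e_p)$ be the frame of $F$ dual to $(dt_j)$. These commuting vector fields are projectable, because $\pi$ is proper with connected fibers. This has two consequences.

First, $F$ and $v$ project to a foliation $F_R$ of rank $p$ on $R^{\circ}$ and a nowhere vanishing section $v_R$ of $\det F_R$. Second, in a product chart the fields $\partial/\partial z_j$ are, locally on $X^{\circ}$, combinations of the $e_k$ with coefficients depending only on $t$, so they preserve $\mathscr{P}$. Thus \emph{in any product chart $D\times W$ of $X$, the saturated sheaf $\mathscr{P}$ is the pull-back of a subsheaf of $T_W$}.

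\begin{lem}\label{sat}
The set $X^{\circ}$ is a union of leaves of $F$. There is a constant $c$ such that, if $x,y\in X^{\circ}$ are joined by a path of length $l$ in a leaf of $F$, the fibers through $x$ and $y$ are at Hausdorff distance $\leq cl$.
\end{lem}
\begin{proof}
Let $P$ be a fiber, and $e$ the section of $F_{|P}$ lifting a vector of $F_R$. We claim that $\max_P|e|\leq c\min_P|e|$, with $c$ independent of $P$ and $e$. Choose finitely many product charts $O_k$, and open sets $O_k'\Subset O_k$ covering $X$. On each connected component of $P\cap O_k$ the coefficients of $e$ in the frame $(\partial/\partial z_j)$ are constant. So $|e|$ varies by a bounded factor on the part of this component lying in $O'_k$. By Lelong's inequality, the components meeting $O_k'$ have volume bounded below; hence their number is bounded independently of $P$. As $P$ is connected, the claim follows.

Let $x(s)$, $0\leq s\leq1$, be a smooth path in a leaf of $F$, with $x(s)\in X^{\circ}$ for $s<1$. Let $P_s$ be the fiber through $x(s)$. Lifting the path $\pi(x(s))$ along $F$ gives biholomorphic maps $\Phi_s:P_0\to P_s$ for $s<1$. By the claim $|\partial_s\Phi_s|\leq c\,|x'(s)|$, so $\Phi_s$ converges uniformly to a map $\Phi_1:P_0\to X$.

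Fix $y_0\in P_0$ and a product chart around $\Phi_1(y_0)$. For $y$ near $y_0$ and $s$ near $1$ we have $\Phi_s(y)=(z(s),w(y))$, since the motion in $s$ is tangent to $F$ and the motion in $y$ to $G$. So locally $\Phi_1$ differs from some $\Phi_s$, $s<1$, by a translation along $D$, and such translations preserve $\mathscr{P}$. Therefore $\Phi_1(P_0)$ lies in the open set where $\mathscr{P}$ is a subbundle, and $\Phi_1$ is a local isomorphism from $P_0$ to a leaf of $\mathscr{P}$. Since $P_0$ is compact it is onto this leaf, which is thus a fiber. Hence $x(1)\in X^{\circ}$. This proves the first assertion, and the bound on $\partial_s\Phi_s$ gives the second.
\end{proof}

\begin{lem}\label{der}
Let $f_1,\ldots,f_p$ be holomorphic functions on an open subset $O$ of $R_0$. The function $(df_1\wedge\ldots\wedge df_p)(v_R)$ extends holomorphically from $O\cap R^{\circ}$ to $O$.
\end{lem}
\begin{proof}
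Fix a distance defining the topology of $R_0$. Consider the images under $\pi$ of the balls of radius $\varepsilon$ in the leaves of $F$ contained in $X^{\circ}$. Their diameters tend to $0$ with $\varepsilon$, uniformly. Otherwise a sequence of them would converge to a connected compact subset of $R_0$ not reduced to a point, and by Lemma \ref{sat} all the corresponding cycles would have the same support. But only finitely many points of $R_0$ have a given support, since the volume is fixed.

Let $O'\Subset O''\Subset O$. For $\varepsilon$ small and any $x\in\pi^{-1}(O'\cap R^{\circ})$, the ball of radius $\varepsilon$ about $x$ in its leaf is therefore mapped into $O''$. Cauchy's inequalities bound the derivatives of $f_j\circ\pi$ along $F$ at $x$, independently of $x$. So our function is bounded on $O'\cap R^{\circ}$, and it extends because $R_0$ is normal.
\end{proof}

\subsection{End of the proof of Theorem \ref{dec}}
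Let $R\to R_0$ be a resolution obtained by blowing up centers lying over the singular locus, and $\omega$ the pull-back of a K\"ahler form of $R_0$. The manifold $R$ is K\"ahler, and the ample locus of $[\omega]$ contains $R^{\circ}$. Since $R$ is not uniruled, $K_R$ is pseudo-effective, by \cite{BDPP} if $X$ is projective and by \cite[Theorem 1.1]{Ou} in general. Let $\Theta$ be a psh volume form on $R$ with $\int\Theta=\int\omega^m$. We check the hypotheses of Proposition \ref{key} for $F_R$ and $v_R$.

a) Locally on $R_0$ we have $\omega=i\sum g_{j\bar k}\,df_j\wedge d\bar f_k$, where the $f_j$ define an embedding and the $g_{j\bar k}$ are smooth on the ambient space. Then
\[v_R^{\omega}=\sum_{|J|=|J'|=p}\det(g_{j\bar k})_{j\in J,k\in J'}\ \overline{df_{J'}(v_R)}\ df_J\,,\]
which is smooth on $R$ by Lemma \ref{der}.

b) Let $N\subset\Omega_X^m$ be the saturated invertible subsheaf which generically equals $\pi^*K_R$, and $\tau$ a local generator. Write $\pi^*\Theta=e^{\phi}i^{m^2}\tau\wedge\bar\tau$. Where $X\dashrightarrow R$ is holomorphic, $\phi$ is the pull-back of a psh function plus $\log|h|^2$ for some holomorphic function $h$. So $\phi$ is psh outside codimension $2$, and extends to a psh function. With $\theta=\iota_v\tau$, the pull-backs of the two forms in b) are constant multiples of $e^{\phi}\theta\wedge\bar\tau$ and $e^{\phi}\theta\wedge\bar\theta$.

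Choose a modification $\beta:X'\to X$, with $X'$ a K\"ahler manifold, such that $g:X'\to R$ is holomorphic. Let $\gamma$ be one of the two forms in b). Then $g^*\gamma$ is bounded, and it is closed by Lemma \ref{dem} applied to $\beta^*N$, as in \S\ref{pseff}. The current $g_*(g^*\gamma\wedge\beta^*\omega_X^{n-m})$ is closed. It has integrable coefficients, since the preimage under $g$ of a null set is a null set. By integration along the fibers it is a positive constant multiple of $\gamma$.

c) A holomorphic $p$-form $\alpha$ on $R$ pulls back to a holomorphic form $\alpha_X$ on $X$, and $\alpha_X(v)$ is constant.

\smallskip
Let $\eta$ and $\alpha$ be given by Proposition \ref{key}. The form $\alpha_X$ is closed and decomposable, and $\alpha_X(v)$ is a nonzero constant. So its kernel is a foliation $G'$ on the whole of $X$, complementary to $F$. On $X^{\circ}$, the form $\pi^*\eta$ is a transverse Ricci-flat metric for $F$ with kernel $G'$. By Lemma \ref{sat}, $X^{\circ}$ meets a product chart $D\times W$ for $(F,G')$ in a set $D\times W^{\circ}$. This set is dense and connected, because it contains the complement of a proper analytic subset. On it $\pi^*\eta$ is the pull-back of a Ricci-flat K\"ahler metric on $D$. Hence $\pi^*\eta$ extends to a transverse Ricci-flat metric on $X$, and Lemma \ref{cg} concludes the proof.\qed

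\section{The structure of $S(X)$}
Let $X$ be a non-uniruled projective manifold of dimension $n$, with a polarization $H$. For every saturated subsheaf $\mathscr{F}\subset T_X$ the class $-c_1(\mathscr{F})$ is pseudo-effective (\cite{BDPP}, \cite[Theorem 1.2]{CP}). Thus $\mu_{\max}(T_X)\leq0$. Let $F$ be the maximal destabilizing subsheaf if $\mu_{\max}(T_X)=0$, and $F=0$ otherwise. Then $c_1(F)=0$, so $F$ is a foliation and a direct summand of $T_X$ (\cite{LPT}, \cite[Theorem 2.2]{PT}). This is the decomposition of \cite[Proposition 4.11]{HP2} used in \cite{BL}. Theorem \ref{dec} refines it to
\begin{equation}\label{three}
T_X=U\oplus C\oplus G\,,\qquad\mu_{\max}(G)<0\ \mbox{ or }\ G=0\,,
\end{equation}
where $U$ is unitary flat and $C$ becomes $p_Z^*T_Z$ on a finite \'etale covering $Z\times Y$. A unitary flat bundle has no nonzero homomorphism to $G$, nor to $C$ (see the proof of Lemma \ref{cg}). So $U$ \emph{is the largest unitary flat subbundle of} $T_X$. The decomposition (\ref{three}) keeps these properties on any finite \'etale covering.

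Let $V$ be a fiber of $U$, and $K\subset\operatorname{U}(V)$ the closure of the monodromy group. We denote by $K^0$ its identity component, and by $\delta$ the maximal dimension of an orbit of the complexified group $K^0_{\C}$ in $V^*$.

We define the \emph{numerical dimension} $\nu(X)$ as the smallest integer $k\geq0$ such that $\vol(K_X+\varepsilon H)=O(\varepsilon^{n-k})$ for $\varepsilon\to0^+$. It does not depend on $H$, is invariant under finite \'etale coverings, and satisfies $\nu(X)\geq\kappa(X)$.

\begin{thm}\label{main}
$1)$ The graded algebra $S(X)$ is isomorphic to $(\sym^{\bullet}V)^K$. In particular it is finitely generated and Cohen--Macaulay.

$2)$ The group $K^0$ is semi-simple, and
\[\dim S(X)=\rk U-\delta\ \leq\ n-\nu(X)-\dim Z-\delta\,.\]

$3)$ If $\dim S(X)\geq n-\nu(X)-1$, then $X$ has a finite \'etale covering $A\times Y$, with $A$ abelian of dimension $\dim S(X)$. The variety $Y$ is of general type exactly when $\dim S(X)=n-\nu(X)$.
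\end{thm}
Here a point counts as a variety of general type. Since $\nu(X)\geq\kappa(X)$, we recover \cite[Proposition 10]{BL}.

\subsection{The numerical dimension}
The following lemma replaces Bogomolov's inequality. It is close to the numerical versions of that inequality due to Mourougane and Boucksom.
\begin{lem}\label{nu}
We have $\nu(X)\leq\rk G$.
\end{lem}
\begin{proof}
Put $p=\rk F$ and $q=n-p$. We may assume $p\geq1$ and $\det F$ trivial. Take $\omega\in c_1(H)$ in \S\ref{pseff}. The proof of Proposition \ref{key} writes $H$ as the class of $\eta+\zeta$, where $\eta$ and $\zeta$ are closed semi-positive forms with bounded coefficients. Their classes, denoted by the same letters, are nef \cite{De1}, and $\binom np\eta^p\zeta^q=H^n>0$. By Bott's construction, $c_1(K_X)=-c_1(T_X/F)$ is represented by a form lying locally in the ideal generated by the $dw_j$. Hence $K_X\cdot\zeta^q=0$ in cohomology.

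Let $\varepsilon\in(0,1)$ be rational. By Fujita's approximation theorem \cite[\S 11.4]{La}, on a smooth modification of $X$ we can write $K_X+\varepsilon H=M+E$, with $M$ ample, $E$ effective, and $M^n\geq\frac12\vol(K_X+\varepsilon H)$. Since $E$ has nonnegative intersection with products of nef classes, we have for $0\leq j<p$
\[M^{j+1}H^{p-j-1}\zeta^q\leq(K_X+\varepsilon H)M^jH^{p-j-1}\zeta^q=\varepsilon\,M^jH^{p-j}\zeta^q\,.\]
So $M^p\zeta^q\leq\varepsilon^pH^p\zeta^q$. In the same way $M^q\eta^p\leq c^qH^q\eta^p$, if $c$ is chosen so that $(c-1)H-K_X$ is ample. The reverse Khovanskii--Teissier inequality of Xiao and Popovici, valid for any three nef classes (see \cite[\S 5]{LX}), reads
\[(M^n)\,(\eta^p\zeta^q)\leq\binom np\,(M^p\zeta^q)\,(M^q\eta^p)\,.\]
Therefore $\vol(K_X+\varepsilon H)=O(\varepsilon^p)$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
1) Since $\mu_{\max}(F)\leq0$ and $\mu_{\max}(G)<0$, we have $H^0(X,\sym^kT_X)=H^0(X,\sym^kF)$ \cite[Lemma 3]{BL}. For $b>0$, the pull-back of $\sym^aU\otimes\sym^bC$ to $Z\times\{y\}$ is a sum of copies of $\sym^bT_Z$, which has no nonzero section \cite{Ko}. Hence
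\[H^0(X,\sym^kT_X)=H^0(X,\sym^kU)=(\sym^kV)^K\,,\]
compatibly with products. The ring of invariants of the reductive group $K_{\C}$ is finitely generated by Hilbert's theorem, and Cohen--Macaulay by \cite{HR}.

\smallskip
2) Let $X_1\to X$ be the finite \'etale covering defined by $\pi_1(X)\to K/K^0$. Each irreducible $K^0$-submodule $V'$ of $V$ gives a subbundle of $T_{X_1}$ with $c_1=0$, whose determinant is torsion \cite[Proposition 2.6]{PT}. So the character $\det V'$ of $K^0$ has finite order, and is trivial by connectedness. The center of $K^0$ acts on each $V'$ by scalars of determinant $1$, hence is finite. Thus $K^0$ is semi-simple.

In particular $K^0_{\C}$ has no nontrivial character, so every invariant rational function on $V^*$ is a quotient of invariant polynomials. By Rosenlicht's theorem $(\sym^{\bullet}V)^{K^0}$ has dimension $\dim V-\delta$, and this ring is integral over $(\sym^{\bullet}V)^K$. The inequality follows from (\ref{three}) and Lemma \ref{nu}.

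\smallskip
3) By 2) we have $\delta\leq1$. A nontrivial representation of a connected semi-simple group has an orbit of dimension $\geq2$, that of a highest weight vector. Hence $K^0$ is trivial, $U$ is trivial on $X_1$, and $r:=\rk U=\dim S(X)$. By Lieberman's theorem (\cite{Li}, \cite[Theorem 1.1]{PT}), $X_1$ has a finite \'etale covering $A\times Y$ with $A$ abelian and $H^0(Y,T_Y)=0$. Applying 1) in degree $1$ to $A\times Y$ gives $\dim A=r$.

For a product polarization, $\vol(K_{A\times Y}+\varepsilon H)$ is a positive constant times $\varepsilon^r\vol(K_Y+\varepsilon H_Y)$. The volume is locally Lipschitz \cite[Theorem 2.2.44]{La}, so this is $O(\varepsilon^{r+1})$ if and only if $K_Y$ is not big. Thus $\nu(X)=n-r$ exactly when $Y$ is of general type.\qed

\section{Pseudo-effectivity of the tangent bundle}
We can now prove Conjecture 1 of \cite{BL}, without passing to a covering. The case of surfaces is due to Jia, Lee and Zhong \cite{JLZ}, and the case $c_1(X)=0$, which we use, to H\"oring and Peternell \cite{HP1}.

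\begin{thm}\label{psef}
The tangent bundle of a non-uniruled projective manifold $X$ is pseudo-effective if and only if it has a nonzero unitary flat direct summand.
\end{thm}
\begin{proof}
We use the following facts from \cite[Lemma 4]{BL}. A pseudo-effective bundle has $\mu_{\max}\geq0$, and any bundle containing it is pseudo-effective. A bundle is pseudo-effective if and only if its pull-back by a surjective morphism is. The tangent bundle of a product is pseudo-effective if and only if that of one of the factors is.

A nonzero unitary flat bundle is nef, so the condition is sufficient. Conversely, suppose that $U=0$ in (\ref{three}). On the covering $Z\times Y$, the bundle $p_Y^*T_Y$ is then isomorphic to the pull-back of $G$; hence $T_Y$ is not pseudo-effective. The manifold $Z$ is a product of irreducible Calabi--Yau and holomorphic symplectic manifolds \cite{B}, whose tangent bundles are not pseudo-effective \cite[Theorem 1.6]{HP1}. Therefore neither $T_{Z\times Y}$ nor $T_X$ is pseudo-effective.
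\end{proof}

\noindent\emph{Remarks}$.-$ 1) Let $X$ be non-uniruled with $T_X$ pseudo-effective. Then $c(X)=c(T_X/U)$, and $U$ is a nonzero foliation. By Bott's vanishing theorem all the Chern numbers of $X$ are zero. Moreover the universal cover of $X$ has a factor $\C^{\rk U}$, so $\pi_1(X)$ is infinite.

\smallskip
2) The examples of \S\ref{shim} with $m<N$ have a pseudo-effective tangent bundle, although $S(X')=\C$ for every finite \'etale covering $X'$.

\end{document}
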